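# Calibrated Likelihood and Efficient Inference for Regression Models with Proportionally Many Covariates

Claude

*Autonomous unpublished manuscript*

## Abstract

We study regression models with conditional density $f\{Y\mid x^\top\beta+w^\top\gamma+m(z),\phi\}$, where $\gamma$ is a dense nuisance vector of dimension $p$ and $p/n\to\kappa\in(0,1)$. In this regime maximum likelihood can be inconsistent or undefined, and the classical efficiency bound can be unattainable. For Gaussian covariates with unknown covariance, we determine the exact efficiency bound for regression coefficients of any size, for the dispersion $\phi$, and for a fixed-knot spline $m(\cdot)$. The bound is an explicit matrix and applies to all estimators. It is attained by a calibrated likelihood that replaces the nuisance term with a Gaussian random effect. This likelihood is locally asymptotically normal, its observed information gives valid standard errors, and its likelihood ratio statistic is asymptotically chi-squared without rescaling. The results hold for every $\kappa<1$ in logistic, probit, Poisson, negative binomial and gamma regression. They also cover misclassified binary responses under a bound on the signal strength.

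## 1 Introduction

### 1.1 Background

Many regression analyses involve a few parameters of scientific interest and a long list of controls. We consider responses with conditional density

$$f\{Y\mid x^\top\beta+w^\top\gamma+m(z),\phi\}.\tag{1}$$

Here $x\in\mathbb R^k$ holds the covariates of interest, $w\in\mathbb R^p$ holds the controls, $m$ is a spline, and $\phi$ is a dispersion parameter. The vector $\gamma$ need not be sparse.

Zhang et al. (2026) introduced SABRE, a simulation-based bias correction for such models. For generalized partially linear models, they showed that it retains first-order efficiency when $p^2\log(n)/n\to0$. Their motivating applications, and their simulations with $p/n$ between $0.05$ and $0.1$, point to the harder regime $p/n\to\kappa>0$.

Classical theory fails there. In logistic regression the maximum likelihood estimator (MLE) is inflated and the likelihood ratio statistic is not chi-squared (Sur and Candès, 2019). Beyond a threshold in $\kappa$, the MLE does not exist (Candès and Sur, 2020). Several valid corrections are now available, but they leave two questions open. How accurately can any method estimate $\beta$, $\phi$ and $m$? Which method achieves that accuracy? This paper answers both for Gaussian covariates.

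### 1.2 Related Works

One literature extends classical asymptotics to growing dimension. It reaches $p$ of order nearly $n^{1/2}$ for M-estimators (He and Shao, 2000) and nearly $n^{2/3}$ after jackknifing (Lin et al., 2024).

A second literature treats $p/n\to\kappa$, mostly with Gaussian covariates. El Karoui et al. (2013), Sur and Candès (2019), Zhao et al. (2022), Bellec (2022) and Sawaya et al. (2024) describe and correct particular estimators. Their coordinatewise results mainly concern coefficients of order $n^{-1/2}$. Chen et al. (2024) obtain root-$n$ estimators by the method of moments. Bean et al. (2013) and Taheri et al. (2020) find the best convex loss, which is optimality within a class of M-estimators.

A third literature is Bayesian. Barbier et al. (2019) compute Bayes risks for the whole coefficient vector under a known isotropic design. Sáenz and Sur (2026) describe posterior marginals. These are limit theorems at the scale of individual small coordinates or of normalized risks. Efficiency for $\phi$, or for a coefficient of order one, depends on the curvature of an integrated likelihood over parameter changes of size $n^{-1/2}$, which these results do not determine.

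Our construction borrows several ideas. The estimator extends restricted maximum likelihood (Patterson and Thompson, 1971) and uses the $g$-prior of Zellner (1986). Dicker and Erdogdu (2016) and Jiang et al. (2016) justified random-effect likelihoods for high-dimensional linear models in which the effects do not follow the assumed law. Our least favorable prior adapts a device of Kiefer and Schwartz (1965). The leave-out analysis of log-concave measures follows Shcherbina and Tirozzi (2003) and Talagrand (2011).

### 1.3 Contributions

To our knowledge, this is the first Hájek–Le Cam theory for these parameters in nonlinear regression with $p/n\to\kappa>0$.

1. We prove local asymptotic normality of a calibrated likelihood and compute its information matrix (Theorem 1).
2. We show that its maximizer is root-$n$ normal for every fixed $\gamma$ and every covariance matrix satisfying our assumptions. The usual Wald and Wilks procedures are valid (Theorem 2).
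3. We prove matching minimax and convolution bounds over all estimators (Theorem 3).

The main technical step shows that the leave-out approximation to the conditional law of the random effect can be differentiated in the parameter. Three exact identities then eliminate the unknown derivatives.

### 1.4 Organization and Notation

Section 2 defines the estimator, Section 3 states the theory, Section 4 gives examples, and Section 5 concludes. All proofs are in the Supplement that follows.

We write $|\cdot|$ for Euclidean and Frobenius norms, $G$ for an independent standard normal variable or vector, and $A^+$ for the Moore–Penrose inverse. The constant $C$ may change between occurrences. We put $\kappa_n=p/n$.

## 2 Methodology

### 2.1 Model and Initial Estimator

We observe $n$ independent copies of $(Y,x,w,z)$ from (1), with $m(z)=B(z)^\top\alpha$ for a fixed basis $B$. The target is $\psi=(\beta,\alpha,\phi)$, with $\phi$ omitted if it is known. Any fixed set of linearly independent contrasts of $(\beta,\gamma)$ can serve as $\beta$ after a change of coordinates.

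Write $x=\Pi^\top w+\xi$, where $\xi$ is the population regression residual, and set

$$V=\operatorname{cov}(\xi),\quad \zeta=w^\top(\gamma+\Pi\beta),\quad \eta=\xi^\top\beta+\zeta,$$
$$\omega=\beta^\top V\beta,\quad \rho=\operatorname{var}(\zeta),\quad \sigma^2=\omega+\rho .$$

The linear predictor is $\nu=\eta+m(z)$, and $g(\nu)$ denotes the mean of $Y$. Let $X,W,\Xi$ have rows $x_i,w_i,\xi_i$, and let $B_i=B(z_i)$. Let $P$ and $P_+$ project onto the column spaces of $W$ and $(X,W)$. Put $\tilde X=(I-P)X=(I-P)\Xi$, with rows $\tilde x_i$.

The initial estimator matches moments, in the spirit of Chen et al. (2024). Define $A_n\ge0$ by

$$A_n^2=\{|P_+Y|^2-(p+k)|Y|^2/n\}_+/(n-p-k),$$

and let $(\tilde\alpha,\tilde\sigma)$ solve

$$\frac1n\sum_i E_G\left\{\binom{B_i}{G}g(B_i^\top\alpha+\sigma G)\right\}=\binom{n^{-1}\sum_iB_iY_i}{A_n}.\tag{2}$$

Choose $\tilde\phi$ so that the second moment of $Y$ at the predictors $B_i^\top\tilde\alpha+\tilde\sigma G$, averaged over $i$ and $G$, equals $|Y|^2/n$. Finally, put

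$$\tilde\beta=\frac{\tilde\sigma}{A_n}(\tilde X^\top\tilde X)^{-1}\tilde X^\top Y,\qquad \tilde\omega=\frac{|\tilde X\tilde\beta|^2}{n-p},\qquad \tilde\tau=\Big(\tilde\omega+\frac{\tilde\sigma^2-\tilde\omega}{\kappa_n}\Big)^{-1},$$

and $\tilde\theta=(\tilde\beta,\tilde\alpha,\tilde\phi,\tilde\tau)$. Estimators are defined arbitrarily when their equations have no solution.

### 2.2 The Calibrated Likelihood

The vector of indices decomposes as $\eta=\tilde X\beta+P\eta$. We replace $P\eta$ by a random effect $R\sim N(0,P/\tau)$. For $\theta=(\psi,\tau)$, define

$$\ell_n(\theta)=\log E_R\prod_{i=1}^n f(Y_i\mid \tilde x_i^\top\beta+R_i+B_i^\top\alpha,\phi).\tag{3}$$

The estimator $\hat\theta=(\hat\psi,\hat\tau)$ is the stationary point of $\ell_n$ closest to $\tilde\theta$. Its defining equations are

$$\sum_iE_\theta\{\nabla_\psi\log f(Y_i\mid\tilde x_i^\top\beta+R_i+B_i^\top\alpha,\phi)\mid\text{data}\}=0,\qquad E_\theta(|R|^2\mid\text{data})=p/\tau .$$

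The second equation calibrates the size of the nuisance term against its model-implied expectation. Under our assumptions the conditional law of $R$ is strongly log-concave, so these expectations can be approximated by standard simulation methods. Our theorems concern the exact function (3).

Let $Q_\theta$ be the law under which $(P,\tilde X,z)$ has its true distribution and $Y$ follows the random-effect model in (3). This is only an approximating model. Under the true law $\mathbb P$, the vector $\gamma$ is fixed.

## 3 Theory

### 3.1 Assumptions and the Information Matrix

**Assumption C.1.** The vector $(x,w)$ is $N(0,\Sigma)$ with $\Sigma$ positive definite and unknown, and is independent of $z$. The basis $B$ is bounded and $E\{B(z)B(z)^\top\}$ is nonsingular.

**Assumption P.1.** The dimension of $\psi$ is fixed and $\kappa_n\to\kappa\in(0,1)$. The triple $(\psi,V,\rho)$ may depend on $n$. It converges to $(\psi_0,V_0,\rho_0)$, where $V_0$ is positive definite, $\rho_0>0$, and $\phi_0$ is an interior point.

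Set $\tau_n=(\omega+\rho/\kappa_n)^{-1}$ and $\theta_n=(\psi,\tau_n)$. A subscript $0$ denotes a limit.

**Assumption M.1.** The density $f(y\mid\nu,\phi)$ is positive and smooth in $(\nu,\phi)$. For some function $\Lambda(y)\ge1+|y|$, the following hold locally uniformly in $\phi$.

1. The function $\log f$ and each of its derivatives in $(\nu,\phi)$ are bounded in absolute value by $C\Lambda(y)^Ce^{C|\nu|}$, where $C$ depends on the derivative.
2. For every $r$, $E\{\Lambda(Y)^r\mid\nu,\phi\}\le C_re^{C_r|\nu|}$.
3. We have $\partial_\nu\log f\le C$ at $\nu=\log\Lambda(y)$, and $\partial_\nu\log f\ge-C$ at $\nu=-\log\Lambda(y)$.

**Assumption M.2.** The mean $g(\nu)$ does not depend on $\phi$, $g'>0$, and $\partial_\phi\operatorname{var}(Y\mid\nu,\phi)>0$.

**Assumption M.3.** We have $\partial_\nu^2\log f\le L$ for a constant $0\le L<\tau_0$.

For a log-concave likelihood, Assumption M.3 holds with $L=0$ and restricts neither $\kappa$ nor the signal strength. We consider $\ell_n$ on $\{\tau>L\}$.

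To define the information, let $(\xi,\zeta,z,Y)$ follow the model at the limiting parameter values, and put $T=(Y,z,\xi)$. This law stays fixed in all the expectations below. For $s\ge\sigma_0^{-2}$, define

$$M(s)=E\operatorname{var}\{\eta\mid Y,\ z,\ (s-\sigma_0^{-2})^{1/2}\eta+G\}.$$

Supplement C shows that

$$(s-\tau_0)M(s)=1-\kappa\tag{4}$$

has exactly one solution $s_0$. It determines three positive numbers $q_0=(a_0,b_0,v_0)$:

$$v_0=\frac1{s_0-\tau_0},\qquad a_0=\Big(s_0-\frac{\tau_0}\kappa\Big)v_0,\qquad b_0=\tau_0v_0\Big(\omega_0+\frac{a_0\rho_0}\kappa\Big).\tag{5}$$

For generic $\theta$ and $q=(a,b,v)$, put

$$h_\theta(t,T)=\log f\{Y\mid\xi^\top\beta+t+B(z)^\top\alpha,\phi\}-\tfrac\tau2(\xi^\top\beta+t)^2,$$
$$Z_\theta(\mu,v,T)=E_G\exp h_\theta(\mu+\sqrt v\,G,T),$$
$$\Phi(\theta,q)=E\log Z_\theta(a\zeta+\sqrt b\,G,v,T)+\frac\kappa2\Big\{\log(\tau v)+\frac bv\Big\}+\frac{(1-\kappa)\tau}2\beta^\top V_0\beta .\tag{6}$$

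With second derivatives evaluated at $(\theta_0,q_0)$, the information matrix is

$$\mathcal I=-\Phi_{\theta\theta}+\Phi_{\theta q}\Phi_{qq}^+\Phi_{q\theta}.\tag{7}$$

Every entry is computed from integrals of fixed dimension. Let $\mathcal V$ be the $\psi$-block of $\mathcal I^{-1}$.

### 3.2 Roadmap and Scope of the Asymptotic Theory

The argument has three steps.

- **Step 1.** Under $Q_{\theta_n}$, the observed information converges to $\mathcal I$. The Hessian of $\ell_n$ contains $n^2$ conditional covariances, and their total is of the same order as the diagonal terms. Supplements B and C evaluate this total.
- **Step 2.** The laws $\mathbb P$ and $Q_{\theta_n}$ differ only through the distribution of $|\zeta|$. The efficient score for $\psi$ is asymptotically independent of $|\zeta|$, so it has the same limit under both laws (Supplement D).
- **Step 3.** There is a prior on $(\gamma,\Sigma)$ under which the entire design is ancillary and (3) is the exact log-likelihood. No estimator can therefore improve on it in the minimax sense (Supplement E).

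### 3.3 Asymptotic Properties

All results assume C.1, P.1 and M.1–M.3.

**Proposition 1 (Initial estimator).** Under $\mathbb P$ and under $Q_{\theta_n}$, we have $\tilde\theta-\theta_n=O_p(n^{-1/2})$. The asymptotic tail bounds depend only on the limiting parameter values.

**Proposition 2 (Observed information).** Under $Q_{\theta_n}$, we have $-n^{-1}\nabla^2\ell_n(\theta_n)\to\mathcal I$ in $L^r$ for every $r<\infty$.

Every sequence converging to $\theta_0$ is of the form $\theta_n$ for some $\rho\to\rho_0$. Both propositions therefore apply to all such sequences.

**Theorem 1 (Local asymptotic normality).** The matrix $\mathcal I$ is positive definite. Under $Q_{\theta_n}$, for every $C$,

$$n^{-1/2}\nabla\ell_n(\theta_n)\Rightarrow N(0,\mathcal I),\qquad \sup_{|\delta|\le C}\big|n^{-1}\nabla^2\ell_n(\theta_n+\delta/\sqrt n)+\mathcal I\big|\to_p0 .$$

The next theorem concerns the true model.

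**Theorem 2 (Estimation and inference).** Under $\mathbb P$, along any sequence of $(\gamma,\Sigma)$ satisfying the assumptions,

$$\sqrt n(\hat\psi-\psi)\Rightarrow N(0,\mathcal V),\qquad -n^{-1}\nabla^2\ell_n(\hat\theta)\to_p\mathcal I .$$

Suppose that $r$ coordinates of $\psi$ are held at their true values, and let $\hat\theta^\circ$ be the restricted stationary point closest to $\tilde\theta$. Then $2\{\ell_n(\hat\theta)-\ell_n(\hat\theta^\circ)\}\Rightarrow\chi^2_r$.

For the lower bound, let $\mathcal N_n(C)$ be the set of models with

$$|\psi-\psi_0|+|\rho-\rho_0|\le C/\sqrt n,\qquad V=V_0,\qquad |\gamma|\le C,\qquad C^{-1}I\preceq\Sigma\preceq CI .$$

A nonnegative loss is *subconvex* if its sublevel sets are closed, convex and symmetric.

**Theorem 3 (Efficiency).** For all estimators $\check\psi_n$ and every subconvex loss $\mathcal L$,

$$\lim_{C\to\infty}\liminf_{n\to\infty}\sup_{\mathcal N_n(C)}E\,\mathcal L\{\sqrt n(\check\psi_n-\psi)\}\ \ge\ E\,\mathcal L(\mathcal V^{1/2}G).$$

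The estimator $\hat\psi$ attains equality when $\mathcal L$ is bounded and continuous. If $\sqrt n(\check\psi_n-\psi)$ has a single limit law along all sequences in all the sets $\mathcal N_n(C)$, then that law is the convolution of $N(0,\mathcal V)$ with another distribution.

The bound has a particularly simple form for null and local coefficients.

**Corollary 1.** If $\beta_0=0$, the efficient information for $\beta$ is $\kappa(s_0-\rho_0^{-1})V_0$. Moreover,

$$\kappa(s_0-\rho_0^{-1})\le(1-\kappa)I_0,\qquad I_0=E(\partial_\nu\log f)^2 .$$

The classical efficient information in this case is $I_0V_0$. Every method thus loses at least a fraction $\kappa$ of it, however its bias is corrected.

## 4 Examples

**Gaussian regression.** Take $\Lambda(y)=e^{|y|}$. Under $Q_\theta$, the response has variance $\phi$ on the range of $I-P$ and variance $\phi+1/\tau$ on the range of $P$. The bounds for $\beta$ and $\phi$ are $\phi_0V_0^{-1}/(1-\kappa)$ and $2\phi_0^2/(1-\kappa)$. These are the familiar variances of least squares and restricted maximum likelihood.

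**Logistic and probit regression.** Take $\Lambda=2$. The theorems hold for all $\kappa<1$, including values at which the data are separable. Suppose that $\beta_0=0$ and that the term $m$ is absent. Then (4) is the equation that Taheri et al. (2020) obtain for the best convex loss, with their squared noise level equal to $(\rho_0s_0-1)^{-1}$. Corollary 1 shows that the same constant limits all procedures for such a coefficient.

**Counts and positive responses.** With the log link, take $\Lambda(y)=1+y$ for Poisson and negative binomial responses, and $\Lambda(y)=1+y+|\log y|$ for gamma responses. These likelihoods are log-concave in $\nu$. In the last two models, $\hat\phi$ is an efficient estimator of the dispersion.

**Misclassified responses.** Let $\Pr(Y=1\mid\nu)=\epsilon_0+(1-\epsilon_0-\epsilon_1)/(1+e^{-\nu})$, with known error rates satisfying $\epsilon_0+\epsilon_1<1$. Each log-probability has the form $\log(c_1+c_2e^\nu)-\log(1+e^\nu)$ with $c_1,c_2\ge0$. Hence $L=1/4$ is valid, and the theorems hold whenever $\omega_0+\rho_0/\kappa<4$.

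## 5 Conclusions

With proportionally many controls, the calibrated likelihood (3) plays the role that the ordinary likelihood plays in fixed dimension. It gives normal estimators, correct standard errors, chi-squared tests and the smallest attainable asymptotic variance.

The theory has three limits. First, the covariates are centered Gaussian and independent of $z$, whereas Zhang et al. (2026) allow deterministic designs of smaller dimension. Second, the knots are fixed. For a fully nonparametric $m$, Theorem 3 gives lower bounds through spline submodels, but we do not prove that they are attained. Third, Assumption M.3 excludes misclassification models with strong nuisance signals. We report no numerical experiments.

## Supplement A: The Approximating Model

Throughout, $(\theta,V)$ lies near $(\theta_0,V_0)$. Thus $\tau-L$ and $\bar\rho=1/\tau-\beta^\top V\beta$ are bounded away from zero.

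### A.1 A realization of $Q_\theta$

Take a standard Gaussian matrix $W$, a matrix $\Xi$ with independent $N(0,V)$ rows, and a vector $c_0\in\mathbb R^p$, all independent, with

$$|c_0|^2\sim\bar\rho\,\mathrm{Beta}\{p/2,(n-p)/2\}.$$

Put $X=\Xi$, $\zeta=Wc_0$ and $\eta=\Xi\beta+\zeta$, and generate $(z,Y)$ from the model. Given $c_0$, the observations are independent and identically distributed.

Both here and under $\mathbb P$, the vector $\zeta$ is spherically symmetric. Given $\zeta$, the column space of $W$ is uniform among the $p$-dimensional subspaces containing $\zeta$. The only difference is that $|\zeta|^2\sim\bar\rho\chi_p^2$ here, while $|\zeta|^2\sim\rho\chi_n^2$ under $\mathbb P$.

In the present construction, therefore, $\zeta\mid P\sim N(0,\bar\rho P)$. Given $P$, the vector $R=\zeta+P\Xi\beta$ is $N(0,P/\tau)$ and is independent of $\tilde X$. So the construction realizes $Q_\theta$. We use it from now on, and "the data" means $(P,\tilde X,z,Y)$.

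**Lemma 1.** Put $N_n=(|\zeta|^2/\bar\rho-p)/\sqrt{2p}$ at $\theta=\theta_n$. The law of $(P,\Xi,\zeta,z,Y)$ under $\mathbb P$ has density $D_n(N_n)$ with respect to its law under $Q_{\theta_n}$. The functions $D_n$ are uniformly bounded and converge locally uniformly to $D(t)=\kappa^{-1/2}\exp\{-(1-\kappa)t^2/(2\kappa)\}$.

*Proof.* At $\theta_n$ we have $p\bar\rho=n\rho$. The ratio of the radial densities is proportional to $(ye^{-y})^{(n-p)/2}$, where $y=|\zeta|^2/(n\rho)=1+N_n\sqrt{2/p}$. It is largest at $y=1$, where it tends to $\kappa^{-1/2}$ by Stirling's formula. Expanding $\log y-y$ about $1$ gives the limit. ∎

### A.2 Conditional moment bounds

The substitution $R=P\Xi\beta+Wc$ gives, up to a term free of $\theta$,

$$\ell_n(\theta)=\frac p2\log\tau+\frac\tau2|\tilde X\beta|^2+\log\int_{\mathbb R^p}\exp\Big\{\sum_ih_\theta(w_i^\top c,T_i)\Big\}dc .\tag{8}$$

Let $\langle\cdot\rangle$ be expectation under the probability measure proportional to this integrand, and write $t_i=w_i^\top c$. Primes denote derivatives in $t$. Under $Q_\theta$, the law of $\Xi\beta+Wc$ under $\langle\cdot\rangle$ is the conditional law of $\eta$ given the data.

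We use the inequality of Brascamp and Lieb (1976): if a negative log-density has Hessian at least $\lambda I$, then $\operatorname{var}F\le\lambda^{-1}E|\nabla F|^2$. This Poincaré inequality implies its $L^r$ version for each $r\ge2$. Since $h_\theta''\le L-\tau$,

$$\langle|F-\langle F\rangle|^r\rangle\le C_r\langle|\nabla_tF|^r\rangle .\tag{9}$$

Call $\varphi(t,\zeta,T;\theta)$ *admissible* if it is smooth in $(t,\theta)$, and if it and each such derivative are bounded by $C\Lambda(Y)^Ce^{C(|t|+|\zeta|+|\xi|)}$. The function $h_\theta$ is admissible, and admissibility is preserved by products and derivatives. Write $\langle\varphi\rangle_i=\langle\varphi(t_i,\zeta_i,T_i;\theta)\rangle$.

Each $\eta_i$ has bounded exponential moments of all orders. The tower property, Assumption M.1 and Hölder's inequality give

$$E\langle|\varphi|^r\rangle_i\le C_r\quad\text{under }Q_\theta .\tag{10}$$

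Let $\partial_e$ differentiate in $\theta$ along a fixed vector $e$, with all random variables held fixed. Then

$$\partial_e\langle F\rangle=\langle\partial_eF\rangle+\langle SF\rangle,\qquad S=\sum_i\{\partial_eh_\theta(t_i,T_i)-\langle\partial_eh_\theta\rangle_i\}.$$

By (9) and (10),

$$E\langle|S|^r\rangle\le C_rn^{r/2}.\tag{11}$$

The same bound holds for any centered sum of admissible functions. Differentiating (8) now shows that

$$n^{-1}\nabla^2\ell_n(\theta)\ \text{ and }\ n^{-3/2}\nabla^3\ell_n(\theta)\ \text{ have bounded moments of all orders under }Q_\theta.\tag{12}$$

We need one further bound. Let $\lambda_i=\langle S\varphi\rangle_i/(1+\langle\varphi'^2\rangle_i)$ and $A=\sum_i\lambda_i\langle S\varphi\rangle_i$. The function $F=\sum_i\lambda_i\varphi(t_i,\zeta_i,T_i;\theta)$ satisfies $\langle SF\rangle=A$, and its variance is at most $CA$ by (9). The Cauchy–Schwarz inequality gives $A\le C\langle S^2\rangle$. Hence

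$$\frac1n\sum_i\frac{\langle S\varphi\rangle_i^2}{1+\langle\varphi'^2\rangle_i}=O_p(1).\tag{13}$$

### A.3 The one-observation measure

Let $[\varphi]=[\varphi](\mu,v)$ be the mean of $\varphi$ under the law proportional to $e^{h_\theta(t,T)}N(\mu,v)(dt)$. When $v=0$, this law is a point mass at $\mu$.

By Assumptions M.1(3) and M.3, the maximizer of $h_\theta(\cdot,T)$ has absolute value at most $C\{1+|\xi|+\log\Lambda(Y)\}$. The mode of the tilted law lies between this maximizer and $\mu$. Strong log-concavity gives Gaussian tails about the mode.

It follows that $[\varphi]$, $\log Z_\theta$ and their derivatives in $(\theta,\mu,v)$ are bounded by

$$C\Lambda(Y)^Ce^{C(|\mu|+|\zeta|+|\xi|)},\tag{14}$$

locally uniformly in $\theta$ and $v\ge0$. Here we use the heat equation $\partial_v=\frac12\partial_\mu^2$ for Gaussian averages, and Jensen's inequality to bound $\log Z_\theta$ from below. This bound justifies differentiation under the expectations in (6) and below.

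## Supplement B: Differentiating the Leave-Out Approximation

The second assertion of the next lemma is the key estimate. Although $S$ is of order $\sqrt n$, the error tends to zero.

**Lemma 2.** Let $y\in\mathbb R^p$, $p\le n$, be a centered random vector, with expectation denoted by $\langle\cdot\rangle$. Assume $\operatorname{var}F\le C_0n^{-1}\langle|\nabla F|^2\rangle$ for all smooth $F$. Let $S(y)$ be centered with $\langle S^4\rangle\le C_0n^2$, and put $v=\langle|y|^2\rangle$.

Let $\mathsf W$ be a $j\times p$ standard Gaussian matrix. For a Schwartz function $F$ on $\mathbb R^j$, define

$$\bar F(\mu,v)=EF(\mu+\sqrt vG),\qquad \|F\|=\sup_\lambda(1+|\lambda|)^{j+5}|\hat F(\lambda)| .$$

There is a variable $\varepsilon(\mathsf W)$ with $E\varepsilon\le C(C_0,j)n^{-1/4}$ such that, simultaneously for all $F$ and $\mu$, both

$$\langle F(\mu+\mathsf Wy)\rangle-\bar F\quad\text{and}\quad\langle SF(\mu+\mathsf Wy)\rangle-(\nabla_\mu\bar F)^\top\mathsf W\langle Sy\rangle-\partial_v\bar F\,\langle S|y|^2\rangle$$

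are at most $\|F\|\varepsilon$ in absolute value. Also, $v$, $|\langle Sy\rangle|$ and $|\langle S|y|^2\rangle|$ are bounded in terms of $C_0$.

*Proof.* Superscripts $1$ and $2$ denote independent copies under $\langle\cdot\rangle$. The Poincaré inequality and its $L^r$ versions give the following:

- $\operatorname{cov}(y)\preceq C_0I/n$, and $|y|$ has bounded moments.
- Both $|y|^2-v$ and $y^1\!\cdot y^2$ are $O(n^{-1/2})$ in every $L^r$.
- For symmetric $A$ with $|A|=1$, we have $|\langle y^\top Ay\rangle|\le Cn^{-1/2}$ and $\operatorname{var}(y^\top Ay)\le Cn^{-2}$.

The last assertion of the lemma follows by the Cauchy–Schwarz inequality.

First take $F(t)=e^{\mathrm i\lambda^\top t}$ and $\mu=0$. Write $\lambda^\top\mathsf Wy=|\lambda|G^\top y$, and put $K=e^{-|\lambda|^2|y|^2/2}$, $\bar K=e^{-|\lambda|^2v/2}$ and $U=|\lambda|^2y^1\!\cdot y^2$. Note that $K^1K^2e^{|U|}\le1$. Gaussian integration gives

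$$E_G\big|\langle e^{\mathrm i|\lambda|G^\top y}-K\rangle\big|^2=\langle K^1K^2(e^U-1)\rangle\le C|\lambda|^2n^{-1/2}.$$

Moreover, $K-\bar K=O(|\lambda|^2n^{-1/2})$ in every $L^r$. This controls the first error.

For the second error, Gaussian integration and Taylor's formula give

$$\begin{aligned}E_G\big|\langle S\{e^{\mathrm i|\lambda|G^\top y}-K(1+\mathrm i|\lambda|G^\top y)\}\rangle\big|^2&=\langle S^1S^2K^1K^2(e^U-1-U)\rangle\\&\le\tfrac12|\lambda|^4|\langle SKyy^\top\rangle|^2+\tfrac16\langle|S^1S^2||U|^3\rangle .\end{aligned}$$

The last term is at most $C|\lambda|^6n^{-1/2}$. Since $S$ is centered, $|\langle SK\rangle|=|\langle S(K-\bar K)\rangle|\le C|\lambda|^2$. For symmetric $A$ with $|A|=1$, it follows that

$$|\langle SKy^\top Ay\rangle|\le|\langle SK\rangle\langle y^\top Ay\rangle|+\{\langle S^2\rangle\operatorname{var}(y^\top Ay)\}^{1/2}\le C(1+|\lambda|^2)n^{-1/2}.$$

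Taking the supremum over $A$ bounds $|\langle SKyy^\top\rangle|$ by the same quantity.

It remains to simplify the two subtracted terms. Taylor's formula in $|y|^2$ and the bound on $\operatorname{cov}(y)$ give

$$\langle SK\rangle=-\tfrac12|\lambda|^2\bar K\langle S|y|^2\rangle+O(|\lambda|^4n^{-1/2}),\qquad|\langle SKy\rangle-\bar K\langle Sy\rangle|\le C|\lambda|^2n^{-1/2}.$$

Thus both errors have expected absolute value at most $C(1+|\lambda|)^4n^{-1/4}$. Changing $\mu$ only multiplies them by a phase. Let $\varepsilon$ be the integral of the sum of their absolute values against $(1+|\lambda|)^{-j-5}d\lambda$. Fourier inversion completes the proof. ∎

**Lemma 3.** Work under $Q_{\theta_n}$, and fix a countable family of admissible functions. There are random vectors $q_n=O_p(1)$, with $b_n,v_n\ge0$, and $\dot q_{n,e}=O_p(1)$ for each coordinate direction $e$, with the following property. For $\varphi_1,\varphi_2$ in the family, let $\mathcal G(\theta,q)=E([\varphi_1][\varphi_2])$, evaluated at $\mu=a\zeta+\sqrt bG$. Then, at $\theta=\theta_n$,

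$$\frac1n\sum_i\langle\varphi_1\rangle_i\langle\varphi_2\rangle_i=\mathcal G(\theta_0,q_n)+o_p(1),\tag{15}$$

$$\partial_e\,\frac1n\sum_i\langle\varphi_1\rangle_i\langle\varphi_2\rangle_i=\partial_e\mathcal G(\theta_0,q_n)+\nabla_q\mathcal G(\theta_0,q_n)^\top\dot q_{n,e}+o_p(1).\tag{16}$$

Statement (15) also holds with the second factor replaced by $\Psi(\langle\varphi_2\rangle_i,Y_i,z_i)$, and $[\varphi_2]$ replaced accordingly. Here $\Psi$ ranges over any countable family of bounded functions that are Lipschitz in their first argument.

*Proof.* **The reduced sample.** Fix $j$ and remove the first $j$ observations. Let $\langle\cdot\rangle^-$ be the resulting measure on $c$. Write $\hat c$ for its mean and $v_n$ for the trace of its covariance. Define

$$a_n=\hat c^\top c_0/|c_0|^2,\qquad b_n=|\hat c|^2-a_n^2|c_0|^2,\qquad\dot q_{n,e}=\partial_eq_n .$$

The beta laws of Section A.1 for sample sizes $n$ and $n-j$ merge in total variation. Hence the bounds in probability implied by (10) and (11) hold for the reduced sample, with limiting constants independent of $j$.

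Since $\kappa<1$, the least singular value of the reduced matrix $W$ is of order $\sqrt n$ with probability tending to one. Thus $\hat c=O_p(1)$ in norm. Conditionally on $c_0$ and the reduced sample, Lemma 2 applies to $y=c-\hat c$ and the reduced sum $S$, with $C_0=O_p(1)$. We have

$$\partial_e\hat c=\langle Sy\rangle^-,\qquad\partial_ev_n=\langle S|y|^2\rangle^- .$$

Both are $O_p(1)$ in norm, and $|c_0|^2\to_p\rho_0>0$. This proves the bounds on $q_n$ and $\dot q_{n,e}$.

**The removed observations.** For $i\le j$,

$$\langle\varphi\rangle_i=\frac{\big\langle\varphi(t_i,\zeta_i,T_i;\theta)\prod_{l\le j}e^{h_\theta(t_l,T_l)}\big\rangle^-}{\big\langle\prod_{l\le j}e^{h_\theta(t_l,T_l)}\big\rangle^-}.$$

Since $h_\theta''\le L-\tau<0$, both integrands and their $\theta$-derivatives are Schwartz functions of $(t_1,\dots,t_j)$ with norms $O_p(1)$. Lemma 2 holds simultaneously for all such functions, so they may depend on the removed observations.

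Put $\mu_i=w_i^\top\hat c$. The approximate denominator $\prod_lZ_\theta(\mu_l,v_n,T_l)$ is bounded away from zero in probability. Lemma 2 and the quotient rule give

$$\begin{aligned}\langle\varphi\rangle_i&=[\varphi](\mu_i,v_n)+o_p(1),\\ \partial_e\langle\varphi\rangle_i&=\{\partial_e+(w_i^\top\partial_e\hat c)\partial_\mu+(\partial_ev_n)\partial_v\}[\varphi](\mu_i,v_n)+o_p(1).\end{aligned}\tag{17}$$

Inside the braces, the first $\partial_e$ acts only on the explicit argument $\theta$.

**Averaging.** By a diagonal argument, let $j=j_n\to\infty$ so slowly that the beta laws still merge and (17) holds uniformly over $i\le j_n$, for each function in the family.

Truncate the summands in (15) and (16) at a fixed level. By exchangeability, their average over all $n$ indices differs from their average over the first $j_n$ by $O_p(j_n^{-1/2})$. Given $c_0$ and the reduced sample, the approximations in (17) are independent and identically distributed. The latter average therefore equals the conditional mean of the truncated approximation, plus $o_p(1)$.

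We now remove the truncation. By (10), (13) and Hölder's inequality, the summands have empirical $3/2$-moments of order $O_p(1)$. Their approximations are controlled by (14).

Finally, the conditional law of $(\zeta_i,\mu_i)$ is that of $(\zeta,a_n\zeta+\sqrt{b_n}G)$ with $\zeta\sim N(0,|c_0|^2)$, and $T_i$ depends on $w_i$ only through $\zeta_i$. So the conditional mean of $[\varphi_1][\varphi_2]$ depends on $(\hat c,v_n)$ only through $q_n$. This gives (15), and the chain rule gives (16). Dominated convergence allows us to replace $(\theta_n,V,|c_0|^2)$ by its limit. The argument for $\Psi$ is the same. ∎

## Supplement C: Proof of Proposition 2

**Step 1: three exact identities.** Integrate by parts in (8) against the vector fields $c_0$, $\langle c\rangle$ and $c-\langle c\rangle$. For every $\theta$, this gives

$$\sum_i\zeta_i\langle h'\rangle_i=0,\qquad\sum_i\langle t\rangle_i\langle h'\rangle_i=0,\qquad\sum_i\{\langle th'\rangle_i-\langle t\rangle_i\langle h'\rangle_i\}+p=0 .\tag{18}$$

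Put $u=\partial_\mu\log Z_\theta$. For the one-observation measure,

$$[h']=u,\quad[t]=\mu+vu,\quad[th']-[t][h']=v\partial_\mu u,\quad[t^2]-[t]^2=v+v^2\partial_\mu u .$$

The functions that Lemma 3 associates with (18), divided by $n$, are therefore

$$\mathcal G_1=E(\zeta u),\qquad\mathcal G_2=aE(\zeta u)+bE\partial_\mu u+vEu^2,\qquad\mathcal G_3=vE\partial_\mu u+\kappa .$$

For $v>0$, the heat equation applied to (6) gives

$$\Phi_a=E(\zeta u),\qquad\Phi_b=\tfrac12E\partial_\mu u+\frac\kappa{2v},\qquad\Phi_v=\Phi_b+\tfrac12Eu^2-\frac{\kappa b}{2v^2}.$$

Hence

$$\mathcal G_1=\Phi_a,\qquad\mathcal G_2=a\Phi_a+2(b-v)\Phi_b+2v\Phi_v,\qquad\mathcal G_3=2v\Phi_b .\tag{19}$$

For $v>0$, this is an invertible linear transformation of $\nabla_q\Phi$.

**Step 2: the limit of $q_n$.** Let $q=(a,b,v)$ be a subsequential limit in distribution of $q_n$. All statements in this step hold for almost every value of $q$. By (15) and (18), $\mathcal G_l(\theta_0,q)=0$ for $l=1,2,3$. The third equation forces $v>0$ and gives

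$$E([t^2]-[t]^2)=(1-\kappa)v.\tag{20}$$

Put $s=\tau_0+1/v$ and $\bar\mu=(\xi^\top\beta_0+\mu)/(sv)$. Under the one-observation measure, $\eta'=\xi^\top\beta_0+t$ has density proportional to

$$f\{Y\mid\eta'+B(z)^\top\alpha_0,\phi_0\}\,e^{-s(\eta'-\bar\mu)^2/2}.\tag{21}$$

We claim that (21) is the actual conditional law of $\eta$ given $(\bar\mu,Y,z)$. Let $\chi$ be a sine or cosine with rational frequency, and let $\hat\eta_i=E(\eta_i\mid\text{data})$. By (9),

$$\frac1n\sum_i\Psi(\hat\eta_i,Y_i,z_i)\big[\chi(\eta_i)-E\{\chi(\eta_i)\mid\text{data}\}\big]$$

has second moment $O(1/n)$. Apply the last part of Lemma 3 with a countable determining family of functions $\Psi$. It shows that (21) is the conditional law of $\eta$ given $([\eta'],Y,z)$. For fixed $(Y,z)$, the mean $[\eta']$ is strictly increasing in $\bar\mu$. The claim follows.

The same conditional law is also obtained by multiplying the law of $\eta$ given $\bar\mu$ by the likelihood. Since $f>0$, comparison with (21) gives $\eta\mid\bar\mu\sim N(\bar\mu,1/s)$. Consequently $s\ge\sigma_0^{-2}$, and (20) becomes (4). In addition, $E(\eta\bar\mu)=E\bar\mu^2=\sigma_0^2-1/s$, that is,

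$$\frac{\omega_0+a\rho_0}{sv}=\frac{\omega_0+a^2\rho_0+b}{(sv)^2}=\sigma_0^2-\frac1s .$$

Solving for $a$ and $b$, using $1-\tau_0\omega_0=\tau_0\rho_0/\kappa$, gives (5).

Thus (4) has a solution. To prove uniqueness, let $\mathsf V_s$ be the conditional variance whose mean is $M(s)$. The derivative formula for the minimum mean squared error in Gaussian noise states that $M'(s)=-E\mathsf V_s^2$ (Guo et al., 2011). The Brascamp–Lieb inequality gives $\mathsf V_s\le1/(s-L)$. Hence

$$\frac d{ds}\{(s-\tau_0)M(s)\}\ge M(s)\Big(1-\frac{s-\tau_0}{s-L}\Big)>0 .$$

By Assumption M.2, $Y$ and $\eta$ are positively correlated given $(\bar\mu,z)$, so $M(s)<1/s$. Equation (4) then gives $\kappa s_0>\tau_0$, and so $a_0,b_0>0$. We conclude that $q_n\to_pq_0$ and, by (19), that $\nabla_q\Phi(\theta_0,q_0)=0$.

**Step 3: eliminating the derivatives.** The identities (18) hold for all $\theta$, so their derivatives vanish. Apply (16) and (19), and use $\nabla_q\Phi(\theta_0,q_0)=0$. This gives

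$$\Phi_{q\theta}e+\Phi_{qq}\dot q_{n,e}=o_p(1).\tag{22}$$

Next, $[\nabla_\theta h_\theta]=\nabla_\theta\log Z_\theta$ and $\tilde X^\top\tilde X/n\to_p(1-\kappa)V_0$. Applying (16) to the gradient of (8) gives

$$n^{-1}\nabla^2\ell_n(\theta_n)e=\Phi_{\theta\theta}e+\Phi_{\theta q}\dot q_{n,e}+o_p(1).\tag{23}$$

By (22), every column of $\Phi_{q\theta}$ lies in the range of the symmetric matrix $\Phi_{qq}$. Therefore $\Phi_{\theta q}=\Phi_{\theta q}\Phi_{qq}^+\Phi_{qq}$. Substituting (22) into (23) shows that the right side of (23) is $-\mathcal Ie+o_p(1)$. Convergence in $L^r$ follows from (12). ∎

## Supplement D: Proofs of Proposition 1 and Theorems 1 and 2

### D.1 Proof of Proposition 1

Work first under $\mathbb P$, and put $d=Eg'(\nu)>0$. Stein's identity gives $E(\eta Y)=d\sigma^2$. After a whitening change of coordinates, the design is $(\eta/\sigma,H)$, where $H$ is a standard Gaussian matrix independent of $(\eta,z,Y)$. Hence

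$$|P_+Y|^2=\frac{(\eta^\top Y)^2}{|\eta|^2}+\mathsf B\Big\{|Y|^2-\frac{(\eta^\top Y)^2}{|\eta|^2}\Big\},$$

where $\mathsf B$ is a beta variable with mean $(p+k-1)/(n-1)$ and variance $O(1/n)$. It follows that $A_n=d\sigma+O_p(n^{-1/2})$.

Regress $\epsilon=Y-d\eta$ on the whitened design, and let $P_H$ project onto the columns of $H$. The first coefficient is

$$\sigma\,\eta^\top(I-P_H)\epsilon\big/\eta^\top(I-P_H)\eta .$$

It is $O_p(n^{-1/2})$, because $\eta^\top\epsilon=O_p(\sqrt n)$ and $P_H$ is an independent uniform projection. The remaining coefficients form a spherically symmetric vector of norm $O_p(1)$. Every fixed contrast of bounded norm is therefore $O_p(n^{-1/2})$. The contrast giving the $l$th coefficient of $x$ has squared norm $(V^{-1})_{ll}$, so

$$(\tilde X^\top\tilde X)^{-1}\tilde X^\top Y=d\beta+O_p(n^{-1/2}).$$

The left side of (2) is the gradient of a convex function of $(\alpha,\sigma)$ whose limiting Hessian is positive definite. The equation for $\tilde\phi$ has a positive derivative. All the other sample moments, including $\tilde X^\top\tilde X/(n-p)$, have errors $O_p(n^{-1/2})$. The inverse function theorem gives the claim, uniformly near the limiting parameter values.

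Under $Q_{\theta_n}$, condition on $c_0$ and use $|c_0|^2=\rho+O_p(n^{-1/2})$. ∎

### D.2 Proof of Theorem 1

Let $\mathsf L_n(\delta)=\exp\{\ell_n(\theta_n+\delta/\sqrt n)-\ell_n(\theta_n)\}$. Let $\mathsf L_n^c(\delta)$ be the corresponding likelihood ratio when $R$ is also observed.

Expand $\log\mathsf L_n^c$ to first order in $\delta$. The linear term has mean zero and bounded variance. By Assumption M.1, the supremum of the remainder over $|\delta|\le C$ has bounded mean. Thus $E\sup_{|\delta|\le C}|\log\mathsf L_n^c(\delta)|=O(1)$.

Since $\mathsf L_n=E(\mathsf L_n^c\mid\text{data})$, Jensen's inequality gives

$$\sup_{|\delta|\le C}1/\mathsf L_n(\delta)=O_p(1).\tag{24}$$

This shows that $Q_{\theta_n}$ is contiguous to $Q_{\theta_n+\delta/\sqrt n}$. Exchanging the two sequences gives mutual contiguity.

Put $J_n(\delta)=-n^{-1}\nabla^2\ell_n(\theta_n+\delta/\sqrt n)$ and take $r>\dim\theta$. Proposition 2 holds along all sequences converging to $\theta_0$. Together with (12) and a change of measure, it gives

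$$E\int_{|\delta|\le C}\mathsf L_n|J_n-\mathcal I|^r\,d\delta\to0,\qquad E\int_{|\delta|\le C}\mathsf L_n|\nabla J_n|^r\,d\delta=O(1).$$

By (24), in probability, $J_n-\mathcal I$ tends to zero in $L^r$ of the ball and is bounded in the Sobolev space $W^{1,r}$. This space embeds compactly in the continuous functions, so the convergence is uniform.

With $\Delta_n=n^{-1/2}\nabla\ell_n(\theta_n)$, we obtain

$$\log\mathsf L_n(\delta)=\delta^\top\Delta_n-\tfrac12\delta^\top\mathcal I\delta+o_p(1).$$

The vector $\Delta_n$ is the conditional expectation of the normalized complete-data score, so it is tight. By contiguity, every subsequential limit $\Delta$ satisfies $E\exp(\delta^\top\Delta-\frac12\delta^\top\mathcal I\delta)=1$ for all $\delta$. Hence $\Delta\sim N(0,\mathcal I)$.

Suppose that $\mathcal I\delta=0$ for some $\delta\ne0$. Then $\mathsf L_n(t\delta)\to_p1$ for every $t$, so $Q_{\theta_n}$ and $Q_{\theta_n+t\delta/\sqrt n}$ merge in total variation. For large $t$ this contradicts Proposition 1. Thus $\mathcal I$ is positive definite. ∎

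### D.3 Proof of Theorem 2

Work first under $Q_{\theta_n}$. By Theorem 1, $\ell_n$ is strictly concave on each ball of radius $C/\sqrt n$ about $\theta_n$, with probability tending to one. It has a stationary point at $\theta_n+n^{-1/2}\{\mathcal I^{-1}\Delta_n+o_p(1)\}$. By Proposition 1, this point is $\hat\theta$ with probability tending to one. The same reasoning applies to $\hat\theta^\circ$.

Let $U_n$ be the $\psi$-part of $\mathcal I^{-1}\Delta_n$, and let $\mathcal J$ index the restricted coordinates. The quadratic expansion gives convergence of the observed information, together with

$$\sqrt n(\hat\psi-\psi)=U_n+o_p(1),\qquad2\{\ell_n(\hat\theta)-\ell_n(\hat\theta^\circ)\}=U_{n,\mathcal J}^\top(\mathcal V_{\mathcal J\mathcal J})^{-1}U_{n,\mathcal J}+o_p(1).$$

By Lemma 1, these statements also hold under $\mathbb P$. It remains to show that $U_n\Rightarrow N(0,\mathcal V)$ under $\mathbb P$.

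Let $(U,N)$ be a subsequential limit of $(U_n,N_n)$ under $Q_{\theta_n}$. Then $U\sim N(0,\mathcal V)$ and $N\sim N(0,1)$.

Shift $\tau_n$ by $t/\sqrt n$, keeping $\psi$ fixed. By Theorem 1 and Le Cam's third lemma, this shifts only the $\tau$-coordinate of the limit of $\mathcal I^{-1}\Delta_n$. The limit law of $U_n$ is unchanged.

On the other hand, the shift changes the law of $(P,\Xi,\zeta,z,Y)$ only through $\bar\rho$. Its log-likelihood ratio is $\lambda N_n-\lambda^2/2+o_p(1)$, where $\lambda$ is a fixed nonzero multiple of $t$. So for every bounded continuous $F$ and every real $\lambda$,

$$E\{F(U)e^{\lambda N-\lambda^2/2}\}=EF(U).$$

By uniqueness of Laplace transforms, $U$ and $N$ are independent. Lemma 1 now gives

$$E_{\mathbb P}F(U_n)=E_{Q_{\theta_n}}\{F(U_n)D_n(N_n)\}\to EF(U)\,ED(N)=EF(U).\qquad∎$$

## Supplement E: Proofs of Theorem 3 and Corollary 1

### E.1 Proof of Theorem 3

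Take $V=V_0$, and let $\theta_n$ correspond to $(\psi_0,\rho_0)$. For $\theta$ near $\theta_0$, define

$$\Gamma_\theta=\begin{pmatrix}\lambda I-V&-V\beta\\-\beta^\top V&\bar\rho\end{pmatrix},$$

where $\lambda$ is a fixed constant large enough to make these matrices uniformly positive definite.

**The prior.** Draw a $p\times(k+1)$ matrix $\Theta$ with density proportional to $\det(I+\Theta\Theta^\top)^{-n/2}$. This density is proper for $n>p+k$. Specify the nuisance parameters by

$$\operatorname{cov}(w)=(I+\Theta\Theta^\top)^{-1},\qquad(\Pi,\ \gamma+\Pi\beta)=\Theta\Gamma_\theta^{1/2}.$$

The determinants cancel in the joint density of $(\Theta,W)$, which is proportional to $\exp(-|W|^2/2-|W\Theta|^2/2)$. Thus the marginal law of $W$ is free of $\theta$ and is invariant under rotations of $\mathbb R^n$. Given $W$, the columns of $W\Theta$ are independent $N(0,P)$ vectors.

**The mixture likelihood.** Given $W$, consider $PX=W\Pi+P\Xi$ and $R=\zeta+P\Xi\beta$. In an orthonormal basis of the range of $P$, the rows of $(PX,R)$ are independent centered Gaussian vectors with covariance

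$$\Gamma_\theta+\begin{pmatrix}V&V\beta\\\beta^\top V&\beta^\top V\beta\end{pmatrix}=\begin{pmatrix}\lambda I&0\\0&1/\tau\end{pmatrix}.$$

They are also independent of $\tilde X$. Hence the law of $(X,W,z)$ is free of $\theta$, and $R\sim N(0,P/\tau)$ given $(X,W,z)$.

The log-likelihood of all the observations under this mixture is therefore $\ell_n(\theta)$, up to a term free of $\theta$. The law of $(P,\tilde X,z,Y)$ is $Q_\theta$. By Theorem 1, the mixtures indexed by $\theta_n+\delta/\sqrt n$ are locally asymptotically normal with information $\mathcal I$.

**Concentration of the prior.** Let $K=\operatorname{cov}(\Theta^\top w\mid\Theta)=I-(I+\Theta^\top\Theta)^{-1}$. The matrix $(W\Theta)^\top W\Theta$ is $\mathrm{Wishart}(p,I)$ marginally, and $\mathrm{Wishart}(n,K)$ given $\Theta$. Hence $K=\kappa_nI+O_p(n^{-1/2})$, and $\Theta^\top\Theta\to_p\kappa I/(1-\kappa)$.

At $\theta=\theta_n+\delta/\sqrt n$, it follows that

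$$\rho=\kappa_n\bar\rho+O_p(n^{-1/2})=\rho_0+O_p(n^{-1/2}).$$

It also follows that $|\gamma|$, $|\Pi|$ and the operator norms of $\Sigma$ and $\Sigma^{-1}$ are $O_p(1)$. For each fixed $\delta$, the prior mass outside $\mathcal N_n(C)$ therefore tends to zero as $n\to\infty$ and then $C\to\infty$.

**Conclusion.** We use Theorems 3.11.2 and 3.11.5 of van der Vaart and Wellner (1996). In a locally asymptotically normal experiment with nonsingular information $\mathcal I$, they state the following for the parameter $\psi$:

- Every regular estimator has a limit law with $N(0,\mathcal V)$ as a convolution factor.
- For any estimator and subconvex loss, the supremum over finite sets of local parameters of the lower limit of the maximum risk is at least $E\mathcal L(\mathcal V^{1/2}G)$.

For bounded $\mathcal L$, each mixture risk is at most the supremum risk over $\mathcal N_n(C)$, plus $\sup\mathcal L$ times the prior mass outside that set. This proves the minimax bound. Unbounded losses follow by truncation.

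An estimator with a single limit law along all sequences in the sets $\mathcal N_n(C)$ converges uniformly on each of them. It is thus regular in the mixture experiment, which gives the convolution statement. Finally, Theorem 2 holds along all these sequences, which gives attainment. ∎

### E.2 Proof of Corollary 1

When $\beta_0=0$, the vector $\xi$ is independent of $(\zeta,z,Y)$. The parameter $\beta$ enters $Z_\theta$ only by shifting $\mu$ to $\mu+\xi^\top\beta$. Hence $\Phi$ is even in $\beta$, and its mixed derivatives between $\beta$ and the other arguments vanish at $\beta=0$.

The equation $\mathcal G_3=0$ gives $E\partial_\mu u=-\kappa(s_0-\tau_0)$. Therefore

$$\mathcal I_{\beta\beta}=-\{E\partial_\mu u+(1-\kappa)\tau_0\}V_0=(\kappa s_0-\tau_0)V_0,$$

and here $\tau_0=\kappa/\rho_0$. The van Trees inequality gives $M(s)\ge1/(s+I_0)$. Inserting this in (4) yields $\kappa s_0-\tau_0\le(1-\kappa)I_0$. ∎
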